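\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,booktabs,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\mathrm{Var}}

\title{Lower Bounds on the Error of Fully Interactive Private Protocols for Discrete Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether unrestricted interaction helps locally private users to learn basic properties of their discrete data.
For two central tasks, tight lower bounds were known only when each user speaks once. We remove that restriction.
Testing uniformity on $k$ symbols at distance $\alpha$ requires $\Theta(k/(\alpha^2\epsilon^2))$ users, and counting the distinct elements held by $N$ users incurs error $\Theta(N)$, whatever the number of rounds.
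The proofs compare mixtures of output distributions supported on sparse covers of the data, and show that a private protocol cannot tell these mixtures apart.
The same strategy shows that the worst-case error of two-party $(\epsilon,\delta)$-private protocols, for functions of sensitivity one on $N$-bit inputs, is asymptotically between $\frac12 N/(1+e^\epsilon)$ and $N/(1+e^\epsilon)$, even for a small constant $\delta$.
The previous lower bound was $\Omega(N/\log N)$, for $\delta=o(1/N)$.
\end{abstract}

\section{Introduction}

\IEEEPARstart{A}{distributed} protocol is a procedure by which several parties compute a statistic of their joint data by exchanging messages.
It is \emph{differentially private} (DP)~\cite{dmns} if the distribution of these messages changes little when one record is replaced.
In the \emph{local model}~\cite{klnrs}, every party is a user with a single record, so nobody has to be trusted with the data.

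What can be learned in this model depends on how the users may communicate.
A protocol is \emph{non-interactive} if all users speak simultaneously, \emph{sequentially interactive} if they speak once and in turn, and \emph{fully interactive} if they may speak any number of times.
For some tasks, full interaction reduces the required number of users exponentially~\cite{jmr}.
Hence, a lower bound against one of the first two classes may only reflect a restriction on communication.

For this reason, the cost of local privacy has remained undetermined for two basic questions about discrete data: whether the records are uniformly distributed, and how many distinct values they take.
In this work, we answer both for fully interactive protocols.
We also find the order of the largest error that privacy can force when the data is split between just two parties.

\subsection{Related work}

Acharya \emph{et al.}~\cite{acft} gave a non-interactive uniformity test, with public randomness, that uses $O(k/(\alpha^2\epsilon^2))$ users.
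This is optimal among non-interactive protocols~\cite{act}, and among sequentially interactive ones~\cite{ajm,bb,aclst}.
These works leave the fully interactive case open.
Lower bounds under full interaction are available for mean estimation and related problems~\cite{dr}, and for simple hypothesis testing~\cite{jmnr}.
The general reduction to sequential protocols in~\cite{jmnr} loses a compositionality factor that can be arbitrarily large.

Chen \emph{et al.}~\cite{cgkm} proved that non-interactive protocols count distinct elements with error $\Omega(N)$ for constant $\epsilon$ and $\delta=o(1/N)$.
They also obtained a nearly linear bound for $\epsilon=\log N-O(\log\log N)$, and asked whether their bounds survive full interaction.
To our knowledge, the best bound in that setting has been of order $\sqrt N$, as for summation~\cite{bno,css}.

Two-party privacy was studied by McGregor \emph{et al.}~\cite{mmprtv}.
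For $\delta=0$ and small $\epsilon$, they found a function of sensitivity one that forces a linear error.
Their proof bounds the information revealed on arbitrary inputs, which is not possible for $\delta>0$~\cite{de}.
For $\delta=o(1/N)$, the best bound we know of is $\Omega(N/\log N)$~\cite{cgkm}.

Our approach resembles an idea that Rodr\'iguez-G\'alvez, Bassi, and Skoglund~\cite{rbs} used to bound generalization errors.
Since the output distribution of a private algorithm varies slowly with the type of the dataset, they replace its marginal by a mixture supported on a coarse cover of the types.
Their estimate is in relative entropy and pays the logarithm of the size of the cover.
We show that, for distributed protocols and well-chosen covers, such mixtures are close even in total variation.
A statistic that separates a cover from the rest of the space is then impossible to estimate.

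Several other ingredients have precedents.
Approximation by a random mixture is Wyner's soft covering~\cite{wyner}.
Priors with matching moments are standard~\cite{wy}, and were applied to private counting in~\cite{cgkm}; weights on the squares similar to ours appear in~\cite{spalek}.
The auxiliary variables in the proof of Lemma~\ref{lem:main} are related to the clones of~\cite{fmt} and to the reductions of interactive mechanisms to randomized response in~\cite{lyu,vz}.
The two-party proof uses the unpredictability of private inputs~\cite{mmprtv}, hashing of block sources~\cite{ill,vadhan}, and a cut-and-paste argument in the spirit of~\cite{bjks}.

\subsection{Contribution and organization of the paper}

Our main tool is a smoothness lemma for fully interactive local protocols.
It says that the $\ell$th finite difference of the output distribution, with respect to the count of one symbol, is of order $N^{-\ell/2}$.
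Combined with two different covers, it gives the following theorems, whose terms are defined in Section~\ref{sec:problem}.

\begin{theorem}
\label{th:distinct}
Fix $\eta\in(0,1)$. Let $N$ be sufficiently large, $|\cZ|\geq N$, and $\delta\leq 1/(10N)$.
No fully interactive $(\epsilon,\delta)$-DP local protocol computes the number of distinct elements
\begin{enumerate}
\item with error $\eta^{5/2}N/320$, if $\epsilon\leq(1-\eta)\log N$;
\item with error $N/\big(10(\log N)^{5/2}\big)$, if $\epsilon\leq\log N-4\log\log N$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{th:uniform}
Let $|\cZ|=k\geq250$, $0<\alpha\leq1/40$, $0<\epsilon\leq1$, and $\delta\leq\epsilon^2/N$.
If a fully interactive $(\epsilon,\delta)$-DP local protocol with $N$ users tests uniformity at distance $\alpha$, then
\begin{equation}
N\geq c\,\frac{k}{\alpha^2\epsilon^2},
\end{equation}
where $c>0$ is an absolute constant.
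\end{theorem}

The first bound of Theorem~\ref{th:distinct} has the order of the trivial error $N$, and Theorem~\ref{th:uniform} matches the test of~\cite{acft}.
A third cover yields the two-party result.

\begin{theorem}
\label{th:two}
Fix $\epsilon>0$, let $p=1/(1+e^\epsilon)$, and fix $\rho\in(0,p)$.
There is a $\delta>0$ such that, for all sufficiently large $N$, some function of sensitivity one on $\{0,1\}^N\times\{0,1\}^N$ cannot be computed with error $\rho N/2$ by any $(\epsilon,\delta)$-DP two-party protocol.
For $\delta\leq(\log N)/N$, the function can be chosen computable in polynomial time.
Conversely, every function of sensitivity one can be computed with error $pN+O(\sqrt N)$ by an $(\epsilon,0)$-DP two-party protocol.
\end{theorem}

Sections~\ref{sec:notation} to~\ref{sec:prelim} fix the notation, the model, and the elementary facts we need.
Section~\ref{sec:main} states the lemma and the three covering results, and Section~\ref{sec:discussion} compares them with earlier bounds.
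The proofs are collected in the Appendix.

\section{Notation}
\label{sec:notation}

We write $[n]=\{1,\ldots,n\}$ and $(t)_+=\max\{t,0\}$.
Logarithms are natural unless a base is shown, and $h$ is the binary entropy in bits.
The point mass at $z$ is $\mathbf 1_z$.
The $\ell$th elementary symmetric polynomial is $e_\ell(x)=\sum_{|A|=\ell}\prod_{i\in A}x_i$.
For distributions on a countable set, $\TV(P,Q)=\frac12\|P-Q\|_1=\sum_w(P(w)-Q(w))_+$.

\begin{definition}
Two distributions $P$ and $Q$ are \emph{$(\epsilon,\delta)$-close} if, for every event $E$, we have $P(E)\leq e^\epsilon Q(E)+\delta$ and $Q(E)\leq e^\epsilon P(E)+\delta$.
\end{definition}

\section{Problem Formulation}
\label{sec:problem}

A dataset $s$ is a sequence of records from a finite alphabet $\cZ$, divided among several parties.
In a \emph{local} protocol, each of $N$ users holds one record.
In a \emph{two-party} protocol, each party holds $N$ bits.
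The parties write on a public board, whose final content is the \emph{transcript} $W$.

\begin{assumption}
\label{ass:protocol}
At each step, the board determines who speaks.
The speaker draws a message from a distribution that depends only on its own input and on the board.
The message set is countable and the number of steps is finite, but otherwise both are arbitrary.
The output is a function of $W$.
\end{assumption}

This is the fully interactive model.
Public coins are messages that ignore the input.
Private coins kept between rounds are also covered: given the board and a party's input, they are independent of the other inputs and can be averaged out.

\begin{assumption}
\label{ass:privacy}
The protocol is $(\epsilon,\delta)$-DP, meaning that $P_{W|S=s}$ and $P_{W|S=s'}$ are $(\epsilon,\delta)$-close whenever $s$ and $s'$ differ in one record.
\end{assumption}

Only the whole transcript is constrained. In particular, the privacy losses of a user's individual messages need not add up to $\epsilon$.

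A protocol \emph{computes $f$ with error $\alpha$} if, for every $s$, its output is within $\alpha$ of $f(s)$ with probability at least $2/3$.
The function has \emph{sensitivity one} if replacing a record changes it by at most one.

For testing, the records are i.i.d.\ from an unknown distribution $\mu$, and $U$ is the uniform distribution on $\cZ$.
A protocol \emph{tests uniformity at distance $\alpha$} if it accepts with probability at least $2/3$ when $\mu=U$, and with probability at most $1/3$ when $\TV(\mu,U)>\alpha$.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Transcripts}

Let $x_i$ be the input of party $i$.
For a partial transcript $\tau$, let $a_i(\tau,x_i)$ be the product of the conditional probabilities of the messages that party $i$ wrote in $\tau$.
By Assumption~\ref{ass:protocol}, the probability that $W$ begins with $\tau$ is
\begin{equation}
\prod\nolimits_i a_i(\tau,x_i).
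\label{eq:product}
\end{equation}
If the inputs are random and independent, each factor is replaced by its mean.

\subsection{Types and mixtures}

The \emph{type} of a dataset records how often each symbol occurs.
We do not assume that protocols are symmetric.
Instead, we assign the records of a given type to the users in a uniformly random order.

A prior $\omega$ on datasets induces the mixture $Q_W=\sum_s\omega_sP_{W|S=s}$.
We use two properties of mixtures.
First, total variation is jointly convex, so we may condition on randomness that is common to two priors.
Second, closeness is preserved when two families are mixed with the same weights, also if the mixing index is revealed.
Thus, changing the input distribution of one of several independent users leaves the transcript distributions $(\epsilon,\delta)$-close.

\section{Main Results}
\label{sec:main}

We begin with the smoothness lemma.
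We then apply it to a grid of types and to a random cover of the alphabet, and finish with a cover of the hypercube suited to two parties.

\subsection{Auxiliary lemma}

Consider an $(\epsilon,\delta)$-DP local protocol.
Select $n\geq2$ users, labeled by $[n]$, and fix the records of all the others.
Fix also a symbol $z$ and a distribution $\mu$ on $\cZ$.
For $A\subseteq[n]$, let $P_A$ be the distribution of $W$ when the users in $A$ hold $z$ and those in $[n]\setminus A$ hold i.i.d.\ samples from $\mu$.
Let $R_j$ be the uniform mixture of the $P_A$ with $|A|=j$.

\begin{lemma}
\label{lem:main}
There are distributions $R'_0,\ldots,R'_n$ with $\TV(R_j,R'_j)\leq2j\delta$ whose finite differences
$D_\ell=\sum_{j=0}^\ell(-1)^{\ell-j}\binom\ell jR'_j$ satisfy
\begin{equation}
\|D_\ell\|_1\leq(2e^\epsilon)^{\ell/2}\binom n\ell^{-1/2},\qquad 1\leq\ell\leq n.
\label{eq:high}
\end{equation}
Moreover, with $v=2(e^\epsilon-1)^2+12e^\epsilon\delta$,
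\begin{equation}
\|R_2-2R_1+R_0\|_1\leq\frac{2v}{n-1}+16\delta.
\label{eq:second}
\end{equation}
\end{lemma}
\begin{IEEEproof}
Deferred to Appendix~\ref{app:lemma}.
\end{IEEEproof}

\begin{remark}
Under full interaction, the likelihood ratios of different users can be strongly dependent.
However, only one of them moves at each step, so all their products over distinct users are martingales.
This property replaces independence in the proof, and it does not involve the number of rounds.
\end{remark}

\subsection{Mixtures on a grid of types}

Let $\cZ\supseteq\{0,1,\ldots,k\}$, and let $\nu$ be a distribution on $\{0,\ldots,d\}$, where $kd\leq N/2$.
Draw $J_1,\ldots,J_k$ i.i.d.\ from $\nu$.
Form a dataset with $J_z$ copies of each $z\in[k]$, fill it up with zeros, and order it uniformly at random.
We denote the resulting distribution of $W$ by $Q^\nu_W$.

\begin{proposition}
\label{prop:grid}
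Suppose that $\nu$ and $\nu'$ have the same moments of all orders below $m$, and that $\lambda=30d^2e^\epsilon/(mN)\leq1/4$.
Then, for every $(\epsilon,\delta)$-DP local protocol,
\begin{equation}
\TV\big(Q^\nu_W,Q^{\nu'}_W\big)\leq k\lambda^{m/2}+2N\delta.
\end{equation}
\end{proposition}
\begin{IEEEproof}
Deferred to Appendix~\ref{app:grid}.
\end{IEEEproof}

Theorem~\ref{th:distinct} follows by placing $\nu$ on the even squares and $\nu'$ on the odd squares.
Only the first of these two grids contains types in which some symbols are absent.

\subsubsection{A clarifying example}

Let $\nu$ give probabilities $5/8$ and $3/8$ to the counts $0$ and $4$.
Let $\nu'$ give probabilities $15/16$ and $1/16$ to the counts $1$ and $9$.
Both have mean $3/2$ and second moment $6$.
With $k=\lfloor N/18\rfloor$, the first dataset has about $3k/8$ distinct elements and the second has $k+1$.
Nevertheless, for fixed $\epsilon$, their transcripts are at distance at most $O(N^{-1/2})+2N\delta$.

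\subsection{Mixtures on a random cover of the alphabet}

Write $P^\mu_W$ for the distribution of $W$ when the records are i.i.d.\ from $\mu$.
Draw $Z_1,\ldots,Z_K$ i.i.d.\ from $\mu$, and move half of the mass of $\mu$ onto these points:
\begin{equation}
\tilde\mu=\frac12\mu+\frac1{2K}\sum_{t=1}^K\mathbf 1_{Z_t}.
\label{eq:tilde}
\end{equation}

\begin{proposition}
\label{prop:random}
For every $\mu$, every $K\geq1$, and every $(\epsilon,\delta)$-DP local protocol,
\begin{equation}
\TV\big(\bE[P^{\tilde\mu}_W],P^\mu_W\big)\leq\frac{2Nv+16N^2\delta}{K}.
\end{equation}
If $\epsilon\leq1$ and $\delta\leq\epsilon^2/N$, this is at most $100N\epsilon^2/K$.
\end{proposition}
\begin{IEEEproof}
Deferred to Appendix~\ref{app:random}.
\end{IEEEproof}

Hence, the protocol cannot detect a cover whose size is a large multiple of $N\epsilon^2$.
On the other hand, for $\mu=U$ and $K\geq k$, the distribution $\tilde\mu$ is typically at distance of order $\sqrt{k/K}$ from $U$.
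Comparing these two facts gives Theorem~\ref{th:uniform}.

\subsection{Mixtures on a cover of the hypercube}

Let $p=1/(1+e^\epsilon)$ and $0<\gamma<h(p)/2$.
For a block length $b\leq N$, set $g=\lfloor N/b\rfloor$ and $r=\lfloor b(h(p)-2\gamma)\rfloor$.
Identify $\{0,1\}^b$ with the field $\mathbb F_{2^b}$.
For a nonzero $\theta$ in this field, let $H_\theta(x)$ be the first $r$ bits of $\theta x$.

Let $\varphi_\theta:\{0,1\}^N\to\{0,1\}^{gr}$ apply $H_\theta$ to each of the $g$ consecutive blocks of length $b$, ignoring leftover bits.
Its kernel $\cC_\theta$ is our cover.
Denote by $Q^\theta_W$ the distribution of $W$ when the inputs $(X,Y)$ are uniform subject to $X\oplus Y\in\cC_\theta$.
Denote by $P_W$ its distribution when they are independent and uniform.

\begin{proposition}
\label{prop:cube}
For every $(\epsilon,\delta)$-DP two-party protocol and a uniformly random $\theta\neq0$,
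\begin{equation}
\bE_\theta\big[\TV(Q^\theta_W,P_W)\big]\leq4g\left(\frac\delta\gamma+e^{-\gamma^2b/24}\right).
\end{equation}
\end{proposition}
\begin{IEEEproof}
Deferred to Appendix~\ref{app:cube}.
\end{IEEEproof}

The hard function of Theorem~\ref{th:two} is the Hamming distance from $x\oplus y$ to the union of these covers.

\section{Discussion and Final Remarks}
\label{sec:discussion}

\subsection{Applications}

Identity testing contains uniformity testing as a special case, so Theorem~\ref{th:uniform} also bounds its worst-case complexity.

The number of distinct elements has sensitivity one, and a trusted curator can release it with error $O(1/\epsilon)$~\cite{dmns}.
Theorem~\ref{th:distinct} therefore shows that this statistic attains the largest possible order of separation between the central and local models, even under full interaction.

Under standard cryptographic assumptions, two parties can emulate the curator for efficiently computable functions if privacy is only required computationally~\cite{mprv}.
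Thus, the polynomial-time function of Theorem~\ref{th:two} has constant error under computational privacy and linear error under statistical privacy.

\subsection{Comparison with current bounds}

Table~\ref{tab} lists the strongest earlier bounds known to us.
In the first two rows the improvement is in the class of protocols, which is now unrestricted.
In the third, it is in the order of the bound and in the range of $\delta$.

\begin{table}[ht]
\centering
\caption{Lower bounds before and after this work ($\epsilon$ is fixed in the error bounds)}
\label{tab}
\begin{tabular}{lll}
\toprule
Quantity & Earlier bound & This work\\
\midrule
Error, distinct elements & $\Omega(N)$, non-interactive~\cite{cgkm} & $\Omega(N)$, fully interactive\\
Users, uniformity testing & $\Omega(k/(\alpha^2\epsilon^2))$, sequential~\cite{ajm,bb,aclst} & $\Omega(k/(\alpha^2\epsilon^2))$, fully interactive\\
Error, two parties, $\delta>0$ & $\Omega(N/\log N)$, $\delta=o(1/N)$~\cite{cgkm} & $\rho N/2$ for any $\rho<p$, constant $\delta$\\
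\bottomrule
\end{tabular}
\end{table}

\subsection{Future work}

A factor of two remains between the bounds of Theorem~\ref{th:two}.
Theorem~\ref{th:uniform} does not give the optimal dependence on $\epsilon$ when $\epsilon$ is large, and its condition on $\delta$ may be stronger than necessary.
Finally, our lemma relies on privacy, so it does not settle uniformity testing when fully interactive users are limited only in the number of bits they send.

\appendix

\subsection{Proof of Lemma~\ref{lem:main}}
\label{app:lemma}

Let $L=2e^\epsilon$ and $\bar a_i(\tau)=\sum_x\mu(x)a_i(\tau,x)$.
Expectations over transcripts are taken under $P_\emptyset$.

\subsubsection{Large likelihood ratios are rare}

Call user $i$ \emph{exposed} at $\tau$ if $a_i(\sigma,z)>L\bar a_i(\sigma)$ for some prefix $\sigma$ of $\tau$, possibly $\tau$ itself.
Let $E_i$ be the event that $i$ is exposed at the end of the protocol.
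Partition $E_i$ according to the shortest such prefix.
For $i\in A$, formula~\eqref{eq:product} then gives $P_{A\setminus\{i\}}(E_i)\leq P_A(E_i)/L$.
Since $P_A$ and $P_{A\setminus\{i\}}$ are $(\epsilon,\delta)$-close, we get $P_A(E_i)\leq P_A(E_i)/2+\delta$. That is,
\begin{equation}
P_A(E_i)\leq2\delta\qquad\text{for all } i\in A.
\label{eq:exposed}
\end{equation}

\subsubsection{Bounded martingales}

On partial transcripts of positive probability under $P_\emptyset$, define $G_i(\tau)=a_i(\tau,z)/\bar a_i(\tau)$ if $i$ is not exposed at $\tau$, and $G_i(\tau)=0$ otherwise.
This process starts at $1$, stays in $[0,L]$, and changes only when user $i$ speaks.
In that case, the next message is $u$ with probability $\bar a_i(\tau u)/\bar a_i(\tau)$.
Because $\sum_ua_i(\tau u,z)=a_i(\tau,z)$, the process $G_i$ is a supermartingale.

We now build a martingale $M_i$ with $G_i\leq M_i\leq L$.
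It starts at $1$ and stays constant when another user speaks.
When user $i$ speaks at $\tau$, set
\begin{equation}
M_i(\tau u)=G_i(\tau u)+\kappa\big(L-G_i(\tau u)\big),
\end{equation}
where $\kappa=\kappa(\tau)\in[0,1]$ makes the conditional mean equal to $M_i(\tau)$.
Such a value exists: the mean is at most $G_i(\tau)\leq M_i(\tau)$ for $\kappa=0$, and equals $L\geq M_i(\tau)$ for $\kappa=1$.

At most one $M_i$ changes at each step, so every product $\prod_{i\in A}M_i$ is a martingale.
From now on, $G_i$ and $M_i$ denote the final values. We have
\begin{equation}
\bE\Big[\prod\nolimits_{i\in A}M_i\Big]=1\qquad\text{for all }A\subseteq[n].
\label{eq:moments}
\end{equation}
Therefore, $P'_A=P_\emptyset\prod_{i\in A}M_i$ is a probability distribution.

By~\eqref{eq:product}, the measure $P_\emptyset\prod_{i\in A}G_i$ is the restriction of $P_A$ to the complement of $\bigcup_{i\in A}E_i$.
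This also accounts for transcripts that are possible under $P_A$ but not under $P_\emptyset$, since each of them exposes a user in $A$.
The restricted measure lies below both $P_A$ and $P'_A$, and by~\eqref{eq:exposed} its mass is at least $1-2|A|\delta$. Hence,
\begin{equation}
\TV(P_A,P'_A)\leq2|A|\delta.
\label{eq:repair}
\end{equation}
Let $R'_j$ be the uniform mixture of the $P'_A$ with $|A|=j$.
Then $\TV(R_j,R'_j)\leq2j\delta$.

\subsubsection{Differences of any order}

Expand $\prod_{i\in A}(M_i-1)$ and average over the sets $A$ of size $\ell$.
With $M-1=(M_i-1)_{i\in[n]}$, this gives
\begin{equation}
\|D_\ell\|_1=\binom n\ell^{-1}\bE\big|e_\ell(M-1)\big|.
\label{eq:sym}
\end{equation}

Given $W$, draw independent variables $B_i$ that equal $L$ with probability $M_i/L$, and $0$ otherwise.
By~\eqref{eq:moments}, the probability that $B_i=L$ for all $i\in A$ is $L^{-|A|}$ for every $A$.
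So, unconditionally, the $B_i$ are i.i.d.\ with mean $1$ and variance $L-1$.
Since $e_\ell$ is multilinear, $e_\ell(M-1)=\bE[e_\ell(B-1)\mid W]$.
Jensen's inequality and the orthogonality of the monomials yield
\begin{equation}
\bE\big[e_\ell(M-1)^2\big]\leq\bE\big[e_\ell(B-1)^2\big]=\binom n\ell(L-1)^\ell.
\end{equation}
Together with~\eqref{eq:sym}, this proves~\eqref{eq:high}.

\subsubsection{The second difference}

By~\eqref{eq:moments}, the variables $M_i-1$ are centered and uncorrelated.
The identity $2e_2(x)=(\sum_ix_i)^2-\sum_ix_i^2$ then gives
\begin{equation}
\bE\big|e_2(M-1)\big|\leq\sum\nolimits_i\Var(M_i).
\end{equation}

The distributions $P_{\{i\}}$ and $P_\emptyset$ are $(\epsilon,\delta)$-close.
Combining this with~\eqref{eq:repair}, we find $\bE(M_i-e^\epsilon)_+\leq3\delta$ and $\bE(e^{-\epsilon}-M_i)_+\leq3\delta$.
Thus, the distance $\xi_i$ from $M_i$ to $[e^{-\epsilon},e^\epsilon]$ satisfies $\bE\xi_i\leq6\delta$.
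Moreover, $\xi_i\leq e^\epsilon$ and $|M_i-1|\leq e^\epsilon-1+\xi_i$, so $\Var(M_i)\leq v$.

By~\eqref{eq:sym}, $\|D_2\|_1\leq2v/(n-1)$.
Replacing each $R'_j$ by $R_j$ changes this norm by at most $8\delta+2\cdot4\delta$, which proves~\eqref{eq:second}.
\hfill\IEEEQED

\subsection{Proofs of Proposition~\ref{prop:grid} and Theorem~\ref{th:distinct}}
\label{app:grid}

\subsubsection{The proposition}

We change the distributions of $J_1,\ldots,J_k$ from $\nu$ to $\nu'$, one at a time.
When changing $J_z$, condition on the positions of all the symbols other than $0$ and $z$.
These positions are independent of $J_z$, and they leave $n\geq N-(k-1)d\geq N/2+d$ users.
A uniformly random set of $J_z$ of these users holds $z$, and the rest hold $0$.
This is the setting of Lemma~\ref{lem:main} with $\mu=\mathbf 1_0$, and we have to compare $\sum_j\nu(j)R_j$ with $\sum_j\nu'(j)R_j$.

Replacing $R_j$ by $R'_j$ in both mixtures costs at most $4d\delta$.
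Newton's formula states that $R'_j=\sum_\ell\binom j\ell D_\ell$.
Since $\binom j\ell$ is a polynomial of degree $\ell$ in $j$, the terms with $\ell<m$ cancel between the two mixtures.
For $m\leq\ell\leq d$, the coefficients of $D_\ell$ differ by at most $\binom d\ell$, and~\eqref{eq:high} gives
\begin{equation}
\binom d\ell\|D_\ell\|_1
\leq\Big(\frac{ed}\ell\Big)^\ell\Big(\frac{4e^\epsilon\ell}N\Big)^{\ell/2}
=\Big(\frac{4e^2d^2e^\epsilon}{\ell N}\Big)^{\ell/2}\leq\lambda^{\ell/2}.
\end{equation}
Thus, each of the $k$ changes costs at most $4d\delta+\frac12\sum_{\ell\geq m}\lambda^{\ell/2}\leq4d\delta+\lambda^{m/2}$ in total variation.
The claim follows from $kd\leq N/2$.
\hfill\IEEEQED

\subsubsection{The theorem}

Take $m=\lceil3/\eta\rceil$ in the first case and $m=\lfloor\log N\rfloor$ in the second.
Set $d=m^2$ and $k=\lfloor N/(2m^2)\rfloor$, so that $\lambda=30m^3e^\epsilon/N$.
In the first case, $\lambda\leq30m^3N^{-\eta}$; in the second, $\lambda\leq30/\log N$.
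In both, $\lambda\to0$ and $k\lambda^{m/2}\to0$.

Let $I+m$ be binomial with parameters $2m$ and $1/2$.
Let $\nu$ and $\nu'$ be the distributions of $I^2$ given that $I$ is even and odd, respectively.
Both parities have probability $1/2$.
Also, $\bE[(-1)^II^{2t}]=0$ for $t<m$, since it is proportional to a finite difference of order $2m$ of a polynomial of lower degree.
Hence, the moments of order below $m$ agree. Furthermore,
\begin{equation}
\nu'(0)=0,\qquad\nu(0)=2\binom{2m}m4^{-m}\geq\frac1{\sqrt m}.
\end{equation}

Under $\nu'$, there are exactly $k+1$ distinct elements.
Under $\nu$, the number of absent symbols is binomial with parameters $k$ and $\nu(0)$.
Set $\alpha=k/(4\sqrt m)$.
By Chebyshev's inequality, more than $2\alpha$ symbols are absent, except with probability at most $4\sqrt m/k$.

Suppose that a protocol has error $\alpha$.
Its output is at least $k+1-\alpha$ with probability at least $2/3$ under $\nu'$, and with probability at most $1/3+4\sqrt m/k$ under $\nu$.
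Proposition~\ref{prop:grid} then gives
\begin{equation}
\frac13\leq k\lambda^{m/2}+2N\delta+\frac{4\sqrt m}k\leq\frac15+o(1),
\end{equation}
which is false for large $N$.
Finally, $\alpha\geq N/(10m^{5/2})$ for large $N$, and $m\leq4/\eta$ in the first case.
\hfill\IEEEQED

\subsection{Proofs of Proposition~\ref{prop:random} and Theorem~\ref{th:uniform}}
\label{app:random}

\subsubsection{The proposition}

Give every user an independent uniform label in $[2K]$.
For $0\leq t\leq K$, define experiment $t$ as follows: a user with label $j\leq t$ holds $Z_j$, and every other user holds a fresh sample from $\mu$.
The transcript has distribution $P^\mu_W$ in experiment $0$, and $\bE[P^{\tilde\mu}_W]$ in experiment $K$.

To compare experiments $t-1$ and $t$, condition on $Z_1,\ldots,Z_{t-1}$ and on the sets of users with labels $1,\ldots,t-1$.
Each of the remaining $n\leq N$ users independently has label $t$ with probability $q_t=1/(2K-t+1)\leq1/(K+1)$.
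Let $F_z(q)$ be the distribution of $W$ when these users hold i.i.d.\ samples from $\mu_q=(1-q)\mu+q\mathbf 1_z$.
The two experiments then produce $F_z(0)$, which does not depend on $z$, and $\bE_{z\sim\mu}[F_z(q_t)]$.

The distribution of $W$ is multilinear in the input distributions of the users.
Hence, $F_z'(0)$ is linear in $\mathbf 1_z-\mu$, and $\bE_{z\sim\mu}[F'_z(0)]=0$.
If $n\leq1$, then $F''_z=0$.
Otherwise, the identity $\mathbf 1_z-\mu=(\mathbf 1_z-\mu_q)/(1-q)$ gives
\begin{equation}
F''_z(q)=\frac{n(n-1)}{(1-q)^2}\,(R_2-2R_1+R_0),
\end{equation}
where the $R_j$ are those of Lemma~\ref{lem:main} with $\mu_q$ in place of $\mu$.
For $q\leq1/2$, inequality~\eqref{eq:second} yields $\|F''_z(q)\|_1\leq4(2Nv+16N^2\delta)$.

By Taylor's formula with integral remainder, consecutive experiments are at distance at most $q_t^2(2Nv+16N^2\delta)$.
Summing over the $K$ steps proves the first claim.
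For $\epsilon\leq1$, we have $v\leq6\epsilon^2+33\delta$.
If also $\delta\leq\epsilon^2/N$, then $2Nv+16N^2\delta\leq94N\epsilon^2$.
\hfill\IEEEQED

\subsubsection{The theorem}

Take $\mu=U$ and $K=\lfloor k/(1600\alpha^2)\rfloor\geq k$.
Let $T$ be the total variation distance between $U$ and the empirical distribution of $Z_1,\ldots,Z_K$.
By~\eqref{eq:tilde}, $\TV(\tilde\mu,U)=T/2$.

Let $V$ be the centered number of occurrences of a fixed symbol among these $K$ points.
Its variance is $\sigma^2=(K/k)(1-1/k)\geq K/(2k)\geq1/2$, and $\bE V^4\leq3\sigma^4+\sigma^2\leq5\sigma^4$.
H\"older's inequality gives $\bE|V|\geq\sigma^3/\sqrt{\bE V^4}\geq\sigma/\sqrt5$. Therefore,
\begin{equation}
\bE T=\frac k{2K}\,\bE|V|\geq0.15\sqrt{k/K}.
\end{equation}
Changing one $Z_t$ changes $T$ by at most $1/K$.
A function of independent variables with bounded differences $c_t$ has variance at most $\frac14\sum_tc_t^2$~\cite[Corollary~3.2]{blm}, so $\Var(T)\leq1/(4K)$.
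By Chebyshev's inequality, $T>0.05\sqrt{k/K}\geq2\alpha$, except with probability at most $25/k\leq1/10$.

A valid test thus accepts with probability at most $1/3+1/10$ under $\bE[P^{\tilde\mu}_W]$, and at least $2/3$ under $P^U_W$.
Proposition~\ref{prop:random} forces $100N\epsilon^2/K\geq1/5$.
Since $K\geq k/(3200\alpha^2)$, the theorem follows.
\hfill\IEEEQED

\subsection{Proofs of Proposition~\ref{prop:cube} and Theorem~\ref{th:two}}
\label{app:cube}

In the first two steps, $X$ and $Y$ are independent and uniform.

\subsubsection{Each block remains uncertain}

Fix a block of $X$, with bits $X_1,\ldots,X_b$.
Let $V$ consist of $W$ and the earlier blocks of $X$.
Let $\pi_i$ be the smaller of the two posterior probabilities of $X_i$ given $O_i=(V,X_1,\ldots,X_{i-1})$, and set $\xi_i=(1-\pi_i/p)_+$.
The distributions $P_0$ and $P_1$ of $O_i$ given $X_i=0$ and $X_i=1$ are $(\epsilon,\delta)$-close. Hence,
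\begin{equation}
\bE\xi_i=\frac12\sum_o\big(P_0(o)-e^\epsilon P_1(o)\big)_++\frac12\sum_o\big(P_1(o)-e^\epsilon P_0(o)\big)_+\leq\delta.
\end{equation}
Since $h$ is concave and increasing on $[0,1/2]$, we have $h(\pi_i)\geq h(p)-\xi_i$.
By Markov's inequality, $\sum_ih(\pi_i)\geq b(h(p)-\gamma/2)$, except with probability at most $2\delta/\gamma$.

Next, let $\iota_i=-\log_2P(X_i|O_i)\geq0$.
Given $O_i$, its mean is $h(\pi_i)$ and its second moment is at most $3$.
From $e^{-x}\leq1-x+x^2/2$ for $x\geq0$, we obtain
\begin{equation}
\bE\big[e^{t(h(\pi_i)-\iota_i)}\mid O_i\big]\leq e^{3t^2/2},\qquad t\geq0.
\end{equation}
Iterating with $t=\gamma/6$ shows that $\sum_i(h(\pi_i)-\iota_i)\leq\gamma b/2$, except with probability at most $e^{-\gamma^2b/24}$.
Altogether,
\begin{equation}
P(X_1,\ldots,X_b|V)\leq2^{-b(h(p)-\gamma)},
\label{eq:flat}
\end{equation}
except with probability at most $2\delta/\gamma+e^{-\gamma^2b/24}$.

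\subsubsection{The coset is hidden}

Each $H_\theta$ is linear and surjective.
Two distinct blocks have the same image for at most a fraction $2^{-r}$ of the values of $\theta$.

Fix a value of $V$.
Let $P'$ be the posterior of the block restricted to the values that satisfy~\eqref{eq:flat}.
Let $\beta$ be its mass, and let $P'_\theta$ be its image under $H_\theta$. Then
\begin{equation}
\bE_\theta\sum_u\big(P'_\theta(u)-\beta2^{-r}\big)^2\leq\sum_xP'(x)^2\leq2^{-b(h(p)-\gamma)}.
\end{equation}
By the Cauchy--Schwarz inequality, the image of the full posterior is at expected distance at most $1-\beta+2^{-\gamma b/2}$ from uniform.

Now average over $V$, and replace the images of the $g$ blocks by uniform strings, from the last block to the first.
Let $\Delta_X(\theta)$ be the total variation distance between the joint distribution of $(\varphi_\theta(X),W)$ and the product of its marginals.
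Since $2^{-\gamma b/2}\leq e^{-\gamma^2b/24}$, we get
\begin{equation}
\bE_\theta[\Delta_X(\theta)]\leq2g\big(\delta/\gamma+e^{-\gamma^2b/24}\big).
\label{eq:coset}
\end{equation}
The same bound holds for the analogous quantity $\Delta_Y(\theta)$.

\subsubsection{Combining the parties}

For a transcript $w$ with $P_W(w)>0$, define
\begin{equation}
A_w(u)=\frac{\bE[a_1(w,X)\mid\varphi_\theta(X)=u]}{\bE[a_1(w,X)]},
\end{equation}
and define $B_w(u)$ in the same way from $a_2$ and $Y$.
With $w\sim P_W$ and $u$ uniform and independent, $\Delta_X(\theta)=\bE(1-A_w(u))_+$ and $\Delta_Y(\theta)=\bE(1-B_w(u))_+$.

The inputs that define $Q^\theta_W$ can be generated by drawing a uniform $u$, and then drawing $X$ and $Y$ independently and uniformly from $\varphi_\theta^{-1}(u)$.
By~\eqref{eq:product}, $Q^\theta_W(w)=P_W(w)\,\bE_u[A_w(u)B_w(u)]$.
For $A,B\geq0$, we have $(1-AB)_+\leq(1-A)_++(1-B)_+$. Therefore,
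\begin{equation}
\TV(Q^\theta_W,P_W)\leq\Delta_X(\theta)+\Delta_Y(\theta),
\end{equation}
and Proposition~\ref{prop:cube} follows from~\eqref{eq:coset}.
\hfill\IEEEQED

\subsubsection{The theorem}

Set $\gamma=(h(p)-h(\rho))/5$ and take $2/\gamma\leq b\leq\gamma N$.
Let $f(x,y)$ be the Hamming distance from $x\oplus y$ to $\bigcup_{\theta\neq0}\cC_\theta$.
This function has sensitivity one, and it vanishes on the inputs that define each $Q^\theta_W$.

There are fewer than $2^b$ covers, each of density $2^{-gr}$, and $gr\geq N(h(p)-2\gamma)-b-N/b$.
A Hamming ball of radius $\rho N$ has at most $2^{Nh(\rho)}$ points.
So, for independent uniform inputs,
\begin{equation}
\mathbb P\{f(X,Y)\leq\rho N\}\leq2^{2b+N/b-3\gamma N}\leq2^{-\gamma N/2}.
\end{equation}

Suppose that a protocol computes $f$ with error $\rho N/2$.
Its output is at most $\rho N/2$ with probability at least $2/3$ under every $Q^\theta_W$, and with probability at most $1/3+2^{-\gamma N/2}$ under $P_W$.
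By Proposition~\ref{prop:cube},
\begin{equation}
\frac13\leq4g\big(\delta/\gamma+e^{-\gamma^2b/24}\big)+2^{-\gamma N/2}.
\end{equation}
For $b=\lfloor\gamma N\rfloor$ and $\delta=\gamma^2/32$, we have $g\leq2/\gamma$, and the right-hand side is at most $1/4+o(1)$.
For $b=\lceil24\gamma^{-2}\log N\rceil$ and $\delta\leq(\log N)/N$, it is at most $\gamma/6+o(1)$.
Both choices give a contradiction for large $N$.
For each $\theta$, the distance to $\cC_\theta$ is a sum over blocks.
Exhaustive search thus evaluates $f$ in time $2^{2b}\,\mathrm{poly}(N)$, which is polynomial for the second choice.

For the converse, the first party publishes $\tilde x$, obtained by flipping each bit of $x$ independently with probability $p$.
The second party adds Laplace noise of scale $1/\epsilon$ to $f(\tilde x,y)$ and publishes the nearest integer.
This protocol is $(\epsilon,0)$-DP.
Its error is at most the number of flips, plus the magnitude of the noise, plus $1/2$.
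With probability at least $2/3$, this is at most $pN+O(\sqrt N)$.
\hfill\IEEEQED

\end{document}
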